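\documentclass[a4paper]{article}
\usepackage{a4,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{ass}{General Assumptions}
\theoremstyle{definition}
\newtheorem{deff}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\textup{(\alph{enumi})}}
\renewcommand{\labelenumi}{\theenumi}
\renewcommand{\phi}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\de}{\delta}
\newcommand{\om}{\omega}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Gr}{\mathfrak{G}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\sa}{\mathsf{a}}
\newcommand{\sbb}{\mathsf{b}}
\newcommand{\scc}{\mathsf{c}}
\newcommand{\sd}{\mathsf{d}}
\newcommand{\st}{\mathsf{t}}
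\newcommand{\Nploc}{N^{1,p}_{\rm loc}}
\newcommand{\Lipc}{\operatorname{Lip}_c}
\newcommand{\Fol}{\text{\rm F\o l}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\title{Failure of the Liouville theorem for bounded\\
$p$-harmonic and quasiharmonic functions on metric spaces\\
and on groups of intermediate growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\noindent{\small{\bf Abstract}.
By Avez's theorem, bounded harmonic functions on groups of subexponential
growth are constant. We show that this theorem is unstable. For every $p>1$,
the Cayley graph of the first Grigorchuk group has edge weights, arbitrarily
close to $1$ and tending to $1$ at a polynomial rate, which admit a nonconstant
bounded $p$-harmonic function. Hence the unweighted graph carries nonconstant
bounded $Q$-quasiharmonic functions for all $Q>1$. It also loses the classical
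Liouville property when suitable edges are subdivided once. Behind this is a
general criterion. A metric space, with a locally doubling measure and a local
$p$-Poincar\'e inequality, fails the Liouville theorem for every $Q>1$ if it has
an entire $p$-harmonic function with gradient comparable to $1$ and the
Friedrichs constant of its balls is $o(r/{\log\log r})$. This rate is sharp.}

\section{Introduction}

This paper is about the Liouville theorem for bounded $p$-harmonic and
quasiharmonic functions, and about how little it can take to destroy it.
The setting is that of Bj\"orn--Bj\"orn~\cite{BBLiouville}: $1<p<\infty$, and $X$
is a proper connected metric space whose measure $\mu$ is locally doubling and
supports a local $p$-Poincar\'e inequality. A continuous function $u$ is
\emph{$Q$-quasiharmonic} if no compactly supported perturbation lowers its energy
\[
   \int g_u^p\,d\mu,
\]
taken over the set where $u$ is changed, by more than a factor $Q$.
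The case $Q=1$ gives the \emph{$p$-harmonic} functions.

Two general conditions force all bounded quasiharmonic functions in $X$ to be
constant. One is that the doubling property and the Poincar\'e inequality hold
globally, see Kinnunen--Shanmugalingam~\cite{KiSh}. The other is that $X$ is
$p$-parabolic, see \cite[Theorem~1.8]{BBLiouville}. For Cayley graphs, neither
condition reaches beyond polynomial growth. For harmonic functions ($p=2$ and
$Q=1$) much more is true, since Avez~\cite{Avez} proved the Liouville theorem on
every group of subexponential growth. It is natural to ask whether Avez's theorem,
like Moser's Liouville theorem~\cite{Moser} in $\R^n$, extends to uniformly
elliptic equations and to quasiminimizers.

Our first main result shows that it does not, however small the perturbation is.
Graphs are here metric graphs with unit edges and length measure $ds$, weights are
constant on edges, and $|e|$ is the distance from the edge $e$ to a base point.
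Recall that the first Grigorchuk group has subexponential growth~\cite{Grig}.

\begin{thm}\label{thm-Grig}
Let $X$ be the Cayley graph of the first Grigorchuk group with respect to its four
standard generators. Let $1<p<\infty$ and $\beta=\min\{1,p-1\}$.
\begin{enumerate}
\item\label{G-w}
For every $\eps>0$ there is a weight $w$, with
\[
   |w(e)-1|\le\min\{\eps,\,C(1+|e|)^{-\beta/9}\}\quad\text{for all edges }e,
\]
such that $(X,w\,ds)$ carries a nonconstant bounded $p$-harmonic function.
Here $C$ depends only on $p$.
\item\label{G-Q}
For every $Q>1$, the unweighted space $(X,ds)$ carries a nonconstant bounded
$Q$-quasiharmonic function.
\item\label{G-sub}
After inserting one new vertex into each edge of a suitable set of edges, the simple
random walk on the resulting graph has a nonconstant bounded harmonic function.
\end{enumerate}
\end{thm}

By \ref{G-sub}, a Cayley graph of subexponential growth can be quasi-isometric to a
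bounded degree graph without the Liouville property. We know of no earlier example
of this.

The mechanism has little to do with groups. Fix $x_0\in X$ and, for $q\ge1$,
consider the \emph{Friedrichs constant}
\begin{equation}\label{eq-F}
   F_q(r)=\sup\biggl\{\frac{\|\phi\|_{L^q(X)}}{\|g_\phi\|_{L^q(X)}}:
   0\ne\phi\in\Lipc(B(x_0,r))\biggr\}.
\end{equation}
Three simple spaces display the two relevant ingredients, namely a coordinate
function and a small Friedrichs constant.

\begin{example}\label{ex-simple}
(a) In unweighted $\R^2$, the function $x_2$ is $p$-harmonic with gradient of
length~$1$, but $F_p(r)$ grows linearly. The Liouville theorem holds for all $Q$.

(b) On $[0,\infty)$ with $d\mu=e^x\,dx$, the function $F_p$ is bounded, but there is
no coordinate function. Indeed, all quasiharmonic functions are constant, by the
maximum principle on the intervals $[0,r)$, which have only one boundary point.

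(c) In $\R^2$ with $d\mu=e^{x_1}\,dx$, both ingredients are present: $x_2$ is
$p$-harmonic, and an integration by parts gives $F_p\le p$. For $p=2$, the bounded
harmonic functions solve $\Delta u+\partial_1u=0$ and are constant. Nevertheless,
the next theorem shows that the Liouville theorem fails for each $Q>1$.
\end{example}

\begin{thm}\label{thm-metric}
Let $1<p<\infty$, and let $X$ be a proper connected metric space whose measure is
locally doubling and supports a local $p$-Poincar\'e inequality. Assume that
\begin{enumerate}
\item\label{m-f}
there is a $p$-harmonic function $f$ in $X$ with $0<c_0\le g_f\le1$ a.e., and
\item\label{m-F}
$F_p(r)=o(r/{\log\log r})$, as $r\to\infty$.
\end{enumerate}
Then $X$ carries a nonconstant bounded $Q$-quasiharmonic function for every $Q>1$.
\end{thm}

Thus an iterated logarithm of improvement over the Euclidean Friedrichs inequality
is enough. This is the exact threshold.

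\begin{thm}\label{thm-sharp}
For every $1<p<\infty$ and every $Q\ge1$ there is a space which satisfies the
assumptions of Theorem~\ref{thm-metric}, with $o$ replaced by $O$ in \ref{m-F}, and
in which all bounded $Q$-quasiharmonic functions are constant.
\end{thm}

On graphs we obtain solutions of an equation, rather than just quasiminimizers.
For a finite set $W$ of vertices, let $\partial W$ be the set of edges with exactly
one endpoint in $W$, and put
\begin{equation}\label{eq-I}
   I(r)=\max\biggl\{\frac{\#W}{\#\partial W}:\varnothing\ne W\subset B(x_0,r)\biggr\}.
\end{equation}
A \emph{height function} is a Lipschitz $p$-harmonic function whose gradient is
bounded from below on sufficiently many edges, see Definition~\ref{def-height}.

\begin{thm}\label{thm-graph}
Let $1<p<\infty$, and let $X$ be an infinite connected graph of bounded degree, with
a weight $w_0$ bounded away from $0$ and $\infty$. Assume that $(X,w_0\,ds)$ has a
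height function and that $I(r)=o(r/{\log\log r})$.

Then for every $\eps>0$ there is a weight $w$, with $|w/w_0-1|\le\eps$ and
$w/w_0\to1$ at infinity, such that $(X,w\,ds)$ carries a nonconstant bounded
$p$-harmonic function.
\end{thm}

This applies to two large families of groups. As usual, $\Fol(n)$ is the least
cardinality of a nonempty finite set $W$ with $\#W\ge n\,\#\partial W$ (and is
$\infty$ if there is no such set). If a group acts on $\Z$ from the right, we let
\begin{equation}\label{eq-M}
   M(x)=\#\{i\in\Z:\text{exactly one of $i$ and $i\cdot x$ is positive}\}.
\end{equation}

\begin{cor}\label{cor-groups}
Let $1<p<\infty$, and let $\Gamma$ be a finitely generated group satisfying one of
the following conditions\/\textup:
\begin{enumerate}
\item\label{c-ind}
$\Gamma$ has a homomorphism onto $\Z$, and $\log\Fol(n)/(n\log\log n)\to\infty$.
\item\label{c-line}
$\Gamma$ acts on $\Z$ so that the metric of the Schreier graph is comparable to the
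usual one, and $\max_{|x|\le r}M(x)=o(r/{\log\log r})$.
\end{enumerate}
Then some Cayley graph of\/ $\Gamma$ has a weight, bounded away from $0$ and $\infty$,
which admits a nonconstant bounded $p$-harmonic function.
\end{cor}

By Erschler~\cite{ErIso}, condition \ref{c-ind} holds for the Liouville groups
$\Z\wr\Z$ and $(\Z/2\Z)\wr\Z^2$. In \ref{c-line}, every integer counted by $M(x)$ lies
in the inverted orbit of one of boundedly many points near $0$. Sublinear bounds for
inverted orbits underlie several constructions of groups of intermediate growth, see
Bartholdi--Erschler~\cite{BE}, Nekrashevych~\cite{Nek} and
Bartholdi--Nekrashevych--Zheng~\cite{BNZ}.

There are also smooth examples.

\begin{cor}\label{cor-mfld}
There is a normal covering of a closed Riemannian $3$-manifold which has subexponential
volume growth and carries nonconstant bounded $Q$-quasiharmonic functions for all
$1<p<\infty$ and all $Q>1$.
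\end{cor}

All bounded harmonic functions on such a covering are constant, by
Kaimanovich~\cite{Kai}.

\begin{remark}
It is tempting to believe that a Cayley graph satisfies the Liouville theorem for all
bounded quasiharmonic functions only if it has polynomial growth. We do not prove
this. Our method needs a height function, and it says nothing about groups for which
$I(r)$ grows linearly, such as polycyclic groups. For $p\ne2$ we also do not decide
whether $Q=1$ can be allowed in Theorem~\ref{thm-Grig}\,\ref{G-Q}.
\end{remark}

That the Liouville property is not a quasi-isometry invariant of general graphs and
manifolds was discovered by Lyons~\cite{Lyons}, and Benjamini~\cite{Benj} gave
examples of polynomial growth. These spaces were built for the purpose and are far
from homogeneous. Benjamini--Revelle~\cite{BR} found Liouville groups on which Green
functions and recurrence of sets are unstable. On groups of intermediate growth,
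nonconstant bounded harmonic functions were obtained by Erschler~\cite{ErBdy},
Frisch--Hartman--Tamuz--Vahidi Ferdowsi~\cite{FHTV} and Erschler--Zheng~\cite{EZ} for
invariant random walks with unbounded jumps. Theorem~\ref{thm-Grig} instead keeps the
nearest neighbour jumps and gives up exact invariance. Liouville classes for
quasiharmonic functions under local assumptions were introduced in
Bj\"orn--Bj\"orn--Shanmugalingam~\cite{BBS}. In their notation, the spaces in
Theorem~\ref{thm-Grig} and Corollary~\ref{cor-mfld} belong to
$O^2_{HB}\setminus O^2_{QB}$. The quantities \eqref{eq-F} and \eqref{eq-I} are the
isoperimetric profiles inside balls studied by Tessera~\cite{Tess}. Two of our tools
are variants of known ideas. Absorbing lower order terms into the quasiminimizing
constant goes back to Giaquinta--Giusti~\cite{GG}, and the duality between
isoperimetric inequalities and controlled flows is used e.g.\ in
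Block--Weinberger~\cite{BW} and Nowak--\v Spakula~\cite{NS}.

The paper is organized as follows. Section~\ref{sect-prel} fixes the terminology.
Our bounded functions have the explicit form $U(f,\la)$, where $U(\,\cdot\,,\la)$ is a
bounded increasing function, smoothed at a scale $\la$ which grows slowly with the
distance to $x_0$. The functions $U$ and $\la$ are constructed in
Section~\ref{sect-scale}. Theorems~\ref{thm-metric} and~\ref{thm-graph} are then proved
in Sections~\ref{sect-metric} and~\ref{sect-graph}. In Section~\ref{sect-groups} we turn
to groups and deduce Theorem~\ref{thm-Grig} and the two corollaries. The examples
proving Theorem~\ref{thm-sharp} are given in Section~\ref{sect-ex}.

\section{Notation and preliminaries}\label{sect-prel}

\begin{ass}
From now on, $1<p<\infty$ and $X=(X,d,\mu)$ is an unbounded proper connected metric
space. The measure $\mu$ is a complete Borel measure which is positive and finite on
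balls, is locally doubling, and supports a local $p$-Poincar\'e inequality. We fix
$x_0\in X$ and write $|x|=d(x,x_0)$.
\end{ass}

We refer to Bj\"orn--Bj\"orn~\cite{BBbook} and \cite[Section~2]{BBLiouville} for these
notions, for the Newtonian spaces $N^{1,p}(X)$ and $\Nploc(X)$, and for the minimal
$p$-weak upper gradient $g_u$. The Lipschitz functions with compact support in an open
set $\Omega$ are denoted by $\Lipc(\Omega)$. We recall that $g_u=0$ a.e.\ in $\{u=0\}$.

Newtonian functions are absolutely continuous on $p$-almost every curve, and $g_u$ is
the least function dominating the arc length derivative $|u'|$ along $p$-almost every
curve, see \cite[Theorem~1.56 and Lemma~2.14]{BBbook}. Consequently, if
$v,v_1,\dots,v_m\in\Nploc(X)$ and $a_1,\dots,a_m$ are continuous, then
\begin{equation}\label{eq-calc}
   v'=\sum_{j=1}^m a_jv_j'\ \text{ on $p$-almost every curve}
   \quad\Longrightarrow\quad
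   g_v\le\sum_{j=1}^m|a_j|g_{v_j}\ \text{ a.e.}
\end{equation}

\begin{deff}
A continuous function $u\in\Nploc(X)$ is \emph{$Q$-quasiharmonic} in $X$ if
\begin{equation}\label{eq-qmin}
   \int_{\phi\ne0}g_u^p\,d\mu\le Q\int_{\phi\ne0}g_{u+\phi}^p\,d\mu
   \quad\text{for all }\phi\in N^{1,p}(X).
\end{equation}
It is \emph{$p$-harmonic} if this holds with $Q=1$.
\end{deff}

It suffices to verify \eqref{eq-qmin} for $\phi\in\Lipc(X)$, see
Bj\"orn~\cite[Proposition~3.2]{AB} and \cite[Section~3]{BBS}.

By a \emph{graph} we mean an infinite connected simple graph of bounded degree, with
vertex set $V\ni x_0$ and edge set $E$, regarded as a geodesic space with edges of
length one. A \emph{weight} is a function $w:E\to(0,\infty)$. The measure $w\,ds$
satisfies the general assumptions, and $g_u=|u'|$. We orient each edge $e=(x,y)$ so that
$|x|\le|y|$, and put $|e|=|x|$ and $\nabla u(e)=u(y)-u(x)$. By convexity, $u$ is
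$p$-harmonic in $(X,w\,ds)$ if and only if it is linear on each edge and
\begin{equation}\label{eq-graph-harm}
   \sum_{e\in E}w|\nabla u|^{p-2}\nabla u\,\nabla\phi=0
   \quad\text{for all finitely supported }\phi:V\to\R,
\end{equation}
cf.\ \cite[Section~A.5]{BBbook}. Equivalently, the flux $w|\nabla u|^{p-2}\nabla u$ is
balanced at every vertex. Functions on $V$ are always extended linearly to the edges.
If $|w-1|\le\eps<1$, then such a function $u$ is clearly $Q$-quasiharmonic in $(X,ds)$
with $Q=(1+\eps)/(1-\eps)$.

\begin{deff}\label{def-height}
A $p$-harmonic function $f$ on a weighted graph is a \emph{height function} if
$|\nabla f|\le1$ and there are $c_0>0$ and $N\ge1$ such that the endpoints of every edge
can be joined by a path consisting of at most $N$ edges from
\[
   E_*=\{e\in E:|\nabla f(e)|\ge c_0\}.
\]
The edges in $E_*$ are called \emph{steep}.
\end{deff}

\section{Smoothing at a variable scale}\label{sect-scale}

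The iterated logarithm enters through the following lemma. Note that $\log\log\la>1$
when $\la\ge16$.

\begin{lem}\label{lem-U}
There are an absolute constant $C$ and a function $U:\R\times(16,\infty)\to(-1,1)$,
$U=U(t,\la)$, such that $U$ and $U_t$ are continuously differentiable and
\begin{equation}\label{eq-U}
   U_t>0,\qquad |U_{tt}|\le\frac{U_t}{\la},\qquad
   |U_\la|+\la|U_{t\la}|\le C\,U_t\log\log\la.
\end{equation}
\end{lem}

\begin{proof}
Let
\[
   h(t)=\frac{1}{(e+|t|)\log^2(e+|t|)},\qquad H(t)=\int_0^th(s)\,ds
   \qquad\text{and}\qquad k_\la(y)=\frac{e^{-|y|/\la}}{2\la}.
\]
Then $\int_\R h\,dt=2$ and $|H|<1$. Moreover,
\begin{equation}\label{eq-h}
   h(s)\le a^3h(as)\quad\text{for }a\ge1\text{ and }s\ge0,
\end{equation}
because $e+as\le a(e+s)$ and $\log(e+as)\le a\log(e+s)$. Define
\[
   U(t,\la)=(H*k_\la)(t)=\int_\R H(t-\la z)k_1(z)\,dz.
\]
As $h$ is bounded and Lipschitz, and $C^1$ off the origin, dominated convergence gives
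the required smoothness. We have $U_t=h*k_\la>0$, and $|U_{tt}|\le U_t/\la$ since
$|k_\la'|=k_\la/\la$. Furthermore,
\[
   U_\la=-\int_\R h(t-y)\frac{y}{\la}k_\la(y)\,dy
   \quad\text{and}\quad
   \la U_{t\la}=\int_\R h(t-y)\Bigl(\frac{|y|}{\la}-1\Bigr)k_\la(y)\,dy.
\]
So it is enough to show that the mean $m$ of $|y|/\la$, with respect to the probability
measure $h(t-y)k_\la(y)\,dy/U_t$, is at most $C\log\log\la$. By Jensen's inequality,
\begin{equation}\label{eq-Jensen}
   e^{m/2}\le\frac{2(h*k_{2\la})(t)}{(h*k_\la)(t)}.
\end{equation}
Let $T=|t|+\la$. Integrating only over $|y|\le\la$ shows that
$(h*k_\la)(t)\ge\frac12h(T)$.

To estimate the numerator, note that $h(t-y)\le8h(T)$ if $|t-y|\ge\frac12T$, by
\eqref{eq-h}. For all other $y$ we have $|y|\ge\frac12T-\la$, and thus
$k_{2\la}(y)\le e^{-T/(4\la)}/(2\la)$. Hence
\[
   (h*k_{2\la})(t)\le8h(T)+\frac{e^{-T/(4\la)}}{\la}.
\]
Using \eqref{eq-h} again, we see that
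$1/\la\le Ch(\la)\log^2\la\le C(T/\la)^3h(T)\log^2\la$. Since $a^3e^{-a/4}$ is bounded
for $a\ge1$, the right-hand side of \eqref{eq-Jensen} is at most $C\log^2\la$. Taking
logarithms completes the proof.
\end{proof}

We next choose the scale $\la$. Write
\[
   L(r)=\frac{r}{\log\log r},\quad r\ge16.
\]
A \emph{gauge} is a nonincreasing function $\om:[16,\infty)\to(0,\infty)$ such that
$\om(r)\to0$, as $r\to\infty$, and $r^{1/4}\om(r)$ is nondecreasing.

\begin{lem}\label{lem-gauge}
If $0<F(r)=o(L(r))$, then there is a gauge $\om$ such that $F\le\om^2L$ for all
large $r$.
\end{lem}

\begin{proof}
Choose $r_0\ge16$ so that $F\le L$ on $[r_0,\infty)$. Then
\[
   \om(r)=\sup_{s\ge r_0}\biggl(\frac{F(s)}{L(s)}\biggr)^{1/2}
   \min\{1,(s/r)^{1/4}\}
\]
has all the required properties.
\end{proof}

Given a gauge $\om$ and a large parameter $R$, we define three functions on $X$ by
\begin{equation}\label{eq-scales}
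   \rho(x)=R+|x|,\qquad \de=\om(\rho)\qquad\text{and}\qquad\la=\om(\rho)L(\rho).
\end{equation}
The function $r^{1/2}/{\log\log r}$ increases to $\infty$ on $[16,\infty)$. Therefore
$\om^2L\to\infty$ and $\om L$ is nondecreasing. As $\om(r)L(r)/r$ is nonincreasing, it
follows that $\om L$ is locally Lipschitz, with
\begin{equation}\label{eq-deriv}
   0\le(\om L)'(r)\le\frac{\om(r)}{\log\log r},
   \quad\text{and similarly}\quad |\om'(r)|\le\frac{\om(r)}{4r}\quad\text{a.e.}
\end{equation}
For all sufficiently large $R$ we thus have
\begin{equation}\label{eq-la}
   \de\le\om(R)\le1,\qquad 16<\de\la\le\la\le\rho
   \qquad\text{and}\qquad g_\la\log\log\la\le\de\ \text{ a.e.}
\end{equation}

The Friedrichs inequalities on balls can be glued into a Hardy inequality.

\begin{lem}\label{lem-Hardy}
Let $q\ge1$, and let $\om$ be a gauge such that $F_q\le\om^2L$ for all large $r$.
If $R$ is large enough, then
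\[
   \Bigl\|\frac{\phi}{\de\la}\Bigr\|_{L^q(X)}\le16\|g_\phi\|_{L^q(X)}
   \quad\text{for all }\phi\in\Lipc(X).
\]
\end{lem}

\begin{proof}
Let $\ell=\om^2L$, so that $\de\la=\ell(\rho)$. Take $R$ so large that $F_q\le\ell$ on
$[R,\infty)$ and $\om(R)^2\le\frac1{32}$. The functions
$\chi_k=(1-|\log_2\rho-k|)_+$, $k\in\Z$, sum to $1$, and each point lies in at most two
of the sets
\[
   S_k=\{\chi_k>0\}=\{2^{k-1}<\rho<2^{k+1}\}.
\]
If $S_k\ne\varnothing$, then $2^{k+1}>R$ and $\phi\chi_k\in\Lipc(B(x_0,2^{k+1}))$.
Moreover, $\ell(2^{k+1})\le4\ell(\rho)$ in $S_k$, since $\ell(r)/r$ is nonincreasing.
With $G=g_\phi+2|\phi|/\rho$, the Leibniz rule now gives
\[
   \Bigl\|\frac{\phi\chi_k}{\de\la}\Bigr\|_{L^q(X)}
   \le4\|g_{\phi\chi_k}\|_{L^q(X)}\le4\|G\|_{L^q(S_k)}.
\]
Summing the $q$th powers, and using that $\de\la/\rho\le\om(R)^2\le\frac1{32}$, we obtain
\[
   \Bigl\|\frac{\phi}{\de\la}\Bigr\|_{L^q(X)}\le8\|G\|_{L^q(X)}
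   \le8\|g_\phi\|_{L^q(X)}+\frac12\Bigl\|\frac{\phi}{\de\la}\Bigr\|_{L^q(X)}.\qedhere
\]
\end{proof}

\section{Quasiharmonic functions and Theorem~\ref{thm-metric}}\label{sect-metric}

No Euler--Lagrange equation is available in this generality. Instead we turn each
competitor for $U(f,\la)$ into a competitor for $f$, and use convexity.

\begin{proof}[Proof of Theorem~\ref{thm-metric}]
Choose a gauge $\om$ for $F_p$ by Lemma~\ref{lem-gauge}. Let $R$ be large, put
$\eps=\om(R)$ and use the notation \eqref{eq-scales}. Below, $C$ denotes constants
depending only on $p$ and $c_0$. Let
\[
   u=U(f,\la),\qquad A=U_t(f,\la)\qquad\text{and}\qquad D=U_\la(f,\la).
\]
These functions are continuous, $|u|<1$, $A>0$ and $u,A\in\Nploc(X)$. Along $p$-almost
every curve, $u'=Af'+D\la'$. By \eqref{eq-calc}, \eqref{eq-U} and \eqref{eq-la},
\begin{equation}\label{eq-A}
   |D|g_\la\le C\eps A\le C\eps Ag_f
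   \qquad\text{and}\qquad g_A\le\frac{CA}{\la}\quad\text{a.e.}
\end{equation}
Consequently,
\begin{equation}\label{eq-gu}
   (1-C\eps)Ag_f\le g_u\le(1+C\eps)Ag_f\quad\text{a.e.}
\end{equation}
In particular, $u$ is nonconstant when $R$ is large.

Now let $\phi\in\Lipc(X)$, and write $\|\cdot\|$ for the $L^p$-norm on $\{\phi\ne0\}$.
Choose $\tau>0$ such that $\tau A^p\le1$ on $\supp\phi$, and set
$\psi=\tau A^{p-1}\phi$. Then $\psi\in N^{1,p}(X)$ and $\{\psi\ne0\}=\{\phi\ne0\}$.
Since $\phi'=(u+\phi)'-Af'-D\la'$, we have along $p$-almost every curve that
\[
   (f+\psi)'=(1-\tau A^p)f'
   +\tau A^{p-1}\Bigl((u+\phi)'-D\la'+(p-1)\phi\frac{A'}{A}\Bigr).
\]
Let
\[
   G=g_{u+\phi}+|D|g_\la+(p-1)|\phi|\frac{g_A}{A}.
\]
Then \eqref{eq-calc} and the convexity of $t\mapsto t^p$ show that a.e.\ in
$\{\phi\ne0\}$,
\[
   g_{f+\psi}^p\le\Bigl((1-\tau A^p)g_f+\tau A^p\frac GA\Bigr)^p
   \le(1-\tau A^p)g_f^p+\tau G^p.
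\]
As $f$ is $p$-harmonic, $\|g_f\|\le\|g_{f+\psi}\|$. Integrating the last estimate
therefore yields $\|Ag_f\|\le\|G\|$, and so, by \eqref{eq-A},
\begin{equation}\label{eq-main}
   \|Ag_f\|\le\|g_{u+\phi}\|+C\eps\|Ag_f\|+C\|\phi/\la\|.
\end{equation}
Lemma~\ref{lem-Hardy}, together with the fact that $g_\phi=0$ a.e.\ in $\{\phi=0\}$,
implies that
\[
   \|\phi/\la\|\le16\eps\|g_\phi\|\le16\eps(\|g_u\|+\|g_{u+\phi}\|).
\]
We insert this into \eqref{eq-main} and use \eqref{eq-gu}. All the norms are finite,
and hence
\[
   \|g_u\|\le(1+C\eps)\|g_{u+\phi}\|,
\]
provided that $\eps$ is small. Thus $u$ is $(1+C\eps)^p$-quasiharmonic. Finally,
$\eps=\om(R)\to0$ as $R\to\infty$.
\end{proof}

\section{Weighted graphs and Theorem~\ref{thm-graph}}\label{sect-graph}

\emph{In this section, $X$ is a graph and $\beta=\min\{1,p-1\}$.}

\medskip

If $\phi:V\to\R$ vanishes outside $B(x_0,r)$, then integrating \eqref{eq-I} over the
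level sets of $|\phi|$ gives
\begin{equation}\label{eq-coarea}
   \sum_{V}|\phi|\le I(r)\sum_{E}|\nabla\phi|.
\end{equation}
For Lipschitz $\phi$ and an edge $e=(x,y)$ we also have
$\int_e|\phi|\,ds\le|\phi(x)|+\int_e|\phi'|\,ds$ and
$|\nabla\phi(e)|\le\int_e|\phi'|\,ds$. It follows that the Friedrichs constant of
$(X,ds)$ satisfies
\begin{equation}\label{eq-F1}
   F_1(r)\le\Delta I(r)+1,
\end{equation}
where $\Delta$ is the maximal degree.

We shall prove the following quantitative version of Theorem~\ref{thm-graph}.

\begin{prop}\label{prop-graph}
Let $w_0$ be a weight bounded away from $0$ and $\infty$, and assume that $(X,w_0\,ds)$
has a height function $f$. Let $\om$ be a gauge such that $I=O(\om^2L)$. Then there is
a constant $C$ such that for every sufficiently large $R$ there is a weight $w$ with
\[
   \biggl|\frac{w(e)}{w_0(e)}-1\biggr|\le C\om(R+|e|)^\beta,\quad e\in E,
\]
for which $(X,w\,ds)$ carries a nonconstant bounded $p$-harmonic function.
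\end{prop}

\begin{proof}
By \eqref{eq-F1}, we can multiply $\om$ by a constant so that $F_1\le\om^2L$ for
large $r$. All constants below, including those implicit in $O(\,\cdot\,)$, are
independent of $R$, the edges and the test functions. With the notation
\eqref{eq-scales}, define on $V$,
\[
   u=U(f,\la),\qquad A=U_t(f,\la)\qquad\text{and}\qquad b=A^{p-1}.
\]
When one of the functions $\rho$, $\de$, $\la$, $A$ and $b$ is evaluated at an edge
$e=(x,y)$, we mean its value at $x$. We also write $Jv=w_0|\nabla v|^{p-2}\nabla v$.

\emph{Step}~1. \emph{Estimates on one edge $e=(x,y)$.}
By \eqref{eq-deriv},
\[
   |\nabla\la|\le\frac{\de}{\log\log\rho}\qquad\text{and}\qquad
   |\nabla\de|\le\frac{\de}{\rho}\le\frac{\de}{\la}.
\]
Since $|\nabla f|\le1$, it follows from \eqref{eq-U} that $\log U_t$ varies by
$O(1/\la)$ on the segment from $(f(x),\la(x))$ to $(f(y),\la(y))$. Hence
\begin{equation}\label{eq-b}
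   |\nabla b|\le\frac{Cb}{\la}\qquad\text{and}\qquad
   |\nabla(\de b)|\le\frac{C\de b}{\la}.
\end{equation}
In particular, each of $b$, $\de$ and $\la$ has comparable values at neighbouring
vertices. Integrating the derivative of $U$ along the same segment, and using
\eqref{eq-U} and $1/\la\le\de$, we get
\[
   \nabla u=A\,(\nabla f+O(\de)).
\]
The function $t\mapsto|t|^{p-2}t$ is $\beta$-H\"older continuous on bounded sets. Thus,
for large $R$,
\begin{equation}\label{eq-J}
   |Ju-bJf|\le Cb\de^\beta\ \text{ on }E
   \qquad\text{and}\qquad |Ju|\ge\frac bC\ \text{ on }E_*.
\end{equation}
The second estimate shows that the bounded function $u$ is nonconstant.

\emph{Step}~2. \emph{The flux $Ju$ is almost balanced.}
Let $\phi:V\to\R$ have finite support, and put $\Sigma=\sum_Vb|\phi|/\la$. On the edge
$(x,y)$ we have $\nabla(b\phi)=b\nabla\phi+\phi(y)\nabla b$. Since $f$ is $p$-harmonic,
$\sum_EJf\,\nabla(b\phi)=0$. So, by \eqref{eq-b} and \eqref{eq-J},
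\begin{equation}\label{eq-almost}
   \biggl|\sum_EJu\,\nabla\phi\biggr|
   =\biggl|\sum_E(Ju-bJf)\nabla\phi-\sum_{(x,y)\in E}\phi(y)Jf\,\nabla b\biggr|
   \le C\sum_Eb\de^\beta|\nabla\phi|+C\Sigma.
\end{equation}
We apply Lemma~\ref{lem-Hardy} in $(X,ds)$, with $q=1$, to the function which is linear
on the edges and equals $\de b\phi$ on $V$. Together with \eqref{eq-b}, this gives
\[
   \Sigma\le C\sum_E|\nabla(\de b\phi)|\le C\sum_Eb\de|\nabla\phi|+C\om(R)\Sigma.
\]
For large $R$ the last term can be absorbed. As $\de\le\de^\beta$, we may therefore
drop $\Sigma$ from \eqref{eq-almost}, after increasing $C$.

Next, $|\nabla\phi(e)|$ is at most the sum of $|\nabla\phi|$ over a path of at most $N$
steep edges joining the endpoints of $e$. The values of $b\de^\beta$ on this path are
comparable to the value at $e$. Because the degree is bounded, each steep edge is used
by boundedly many $e$. We conclude that
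\begin{equation}\label{eq-steep}
   \biggl|\sum_EJu\,\nabla\phi\biggr|\le C\sum_{E_*}b\de^\beta|\nabla\phi|.
\end{equation}

\emph{Step}~3. \emph{Correcting the weight.}
By \eqref{eq-steep}, the assignment
\[
   (b\de^\beta\nabla\phi)|_{E_*}\longmapsto\sum_EJu\,\nabla\phi
\]
is a well-defined linear functional of norm at most $C$ on a subspace of $\ell^1(E_*)$.
The Hahn--Banach theorem provides us with $\sigma:E_*\to[-C,C]$ such that
\[
   \sum_EJu\,\nabla\phi=\sum_{E_*}\sigma b\de^\beta\nabla\phi
   \quad\text{for all finitely supported }\phi.
\]
Let $w=w_0$ on $E\setminus E_*$, and
\[
   w=w_0\biggl(1-\frac{\sigma b\de^\beta}{Ju}\biggr)\quad\text{on }E_*.
\]
Then $u$ satisfies \eqref{eq-graph-harm}. By \eqref{eq-J}, $|w/w_0-1|\le C\de^\beta$,
and in particular $w>0$ when $R$ is large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-graph}]
Choose a gauge for $I$ by Lemma~\ref{lem-gauge}, and apply Proposition~\ref{prop-graph}
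with $R$ so large that $C\om(R)^\beta\le\eps$.
\end{proof}

In the linear case, two values of the weight are enough.

\begin{lem}\label{lem-two}
Let $p=2$ and $0<w_-<w_+<\infty$. If some weight with values in $[w_-,w_+]$ admits a
nonconstant bounded harmonic function, then so does some weight with values in
$\{w_-,w_+\}$.
\end{lem}

\begin{proof}
Let $u$ be the given function, and fix vertices $x$ and $y$ with $u(x)>u(y)$. Let
$W\subset V$ be finite. For any weight, consider the function $v$ which is harmonic at
the vertices in $W$ and equals $u$ outside $W$. We claim that $v(x)-v(y)$ is monotone
as a function of the weight of any single edge $e$.

Indeed, let $w$ be a weight with $w(e)=w_-$, and let $v_t$ be the solution obtained when
$w(e)$ is increased by $t\ge0$. Let $h$ be the function which vanishes outside $W$ and
satisfies $\sum_Ew\nabla h\nabla\phi=\nabla\phi(e)$ for all $\phi$ vanishing outside $W$.
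Then $\nabla h(e)=\sum_Ew|\nabla h|^2\ge0$, and substitution into the equation shows that
\[
   v_t=v_0-\frac{t\,\nabla v_0(e)}{1+t\,\nabla h(e)}\,h.
\]
This proves the claim.

Start from the given weight, for which $v=u$. One at a time, the finitely many edges
meeting $W$ can be given the weight $w_-$ or $w_+$ without decreasing $v(x)-v(y)$. The
other edges do not affect $v$, and we give them the weight $w_-$. The resulting solution
satisfies $v(x)-v(y)\ge u(x)-u(y)$, and $|v|\le\sup|u|$ by the maximum principle. Now let
$W$ exhaust $V$, and pass to a subsequence along which the weights and the solutions
converge pointwise.
\end{proof}

\section{Groups and Theorem~\ref{thm-Grig}}\label{sect-groups}

Let $\Gamma$ be an infinite group with a finite symmetric generating set $S\not\ni1$.
Its Cayley graph has the edges $\{x,xs\}$, $s\in S$, and the base point $x_0=1$. Thus
$|x|$ is the word length. Recall the function $M$ from \eqref{eq-M}.

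\begin{lem}\label{lem-iso}
Assume that\/ $\Gamma$ acts on $\Z$, and that for each $k\in\Z$ there is $s_k\in S$ with
$k\cdot s_k=k+1$. Then
\[
   I(r)\le\max_{|y|\le r+1}M(y).
\]
\end{lem}

\begin{proof}
Let $W$ be a set of vertices in $B(1,r)$. For $x\in W$, let $i=0\cdot x^{-1}$. If
$i\le0$, we follow the path $x$, $xs_0$, $xs_0s_1,\dots$, whose vertices send $i$ to
$0,1,2,\dots$\,. If $i>0$, we instead follow $x$, $xs_{-1}^{-1}$,
$xs_{-1}^{-1}s_{-2}^{-1},\dots$, whose vertices send $i$ to $0,-1,-2,\dots$\,. In both
cases the vertices are distinct, so the path leaves $W$. Let $e\in\partial W$ be the edge
through which it first does so, and let $y\notin W$ be the outer endpoint of $e$. Then
exactly one of $i$ and $i\cdot y$ is positive.

The pair $(e,i)$ determines $y$ and $i\cdot y$, hence the word that has been followed,
and thus $x$. For a given $e$ there are at most $M(y)$ possible values of $i$. Therefore
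$\#W\le\#\partial W\max_{|y|\le r+1}M(y)$.
\end{proof}

The \emph{first Grigorchuk group} $\Gr$ acts on infinite binary sequences. It is
generated by $\sa$, which changes the first digit, and by $\sbb$, $\scc$ and $\sd$,
which are defined recursively by
\begin{align*}
   (0\zeta)\sbb&=0(\zeta\sa), & (0\zeta)\scc&=0(\zeta\sa), & (0\zeta)\sd&=0\zeta,\\
   (1\zeta)\sbb&=1(\zeta\scc), & (1\zeta)\scc&=1(\zeta\sd), & (1\zeta)\sd&=1(\zeta\sbb).
\end{align*}
The generators are involutions, and $\{1,\sbb,\scc,\sd\}$ is a Klein four-group. Let
$\pi$ denote the deletion of the first digit. Every $x\in\Gr$ has \emph{sections}
$x|_0,x|_1\in\Gr$, determined by
\begin{equation}\label{eq-section}
   \pi((i\zeta)x)=\zeta\,x|_i,\quad i=0,1.
\end{equation}

We need the well-known description of the orbits, and include its short proof. Let $\Xi$
be the set of sequences with infinitely many zeros. For $\xi\in\Xi$, let $\xi\st$ be
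obtained by changing the digit after the first zero. Induction on the number of initial
ones shows that
\begin{equation}\label{eq-two-of-three}
   \text{one of $\sbb$, $\scc$ and $\sd$ fixes $\xi$, and the other two send it to $\xi\st$.}
\end{equation}
Hence each orbit $\OO\subset\Xi$ is a cycle or a two-sided infinite line, with
alternating $\sa$-edges and $\st$-edges. Since $(0\zeta)\st=0(\zeta\sa)$ and
$(1\zeta)\st=1(\zeta\st)$, the set $\pi\OO\subset\Xi$ is again an orbit. The map
$\pi:\OO\to\pi\OO$ is two-to-one, collapses the $\sa$-edges, and sends $\st$-edges to
edges. The cardinality of a finite orbit would thus be divisible by every power of $2$.
So all orbits in $\Xi$ are lines, and $\pi$ is a monotone map between them.

The next estimate is a variant of the bound for inverted orbits in
Bartholdi--Erschler~\cite{BE}. The weighted length used in its proof is due to
Bartholdi~\cite{Bart}. Let $\eta=0.8105\ldots$ be the real root of
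$\eta^3+\eta^2+\eta=2$, and let
\[
   \alpha=\frac{\log2}{\log(2/\eta)}=0.7674\ldots<\frac79.
\]

\begin{lem}\label{lem-cross}
For $x\in\Gr$, let $M^*(x)$ be the supremum, over all orbits $\OO\subset\Xi$ and all
edges $e$ of $\OO$, of the number of points $\xi\in\OO$ such that $e$ separates $\xi$
from $\xi x$. Then $M^*(x)\le C|x|^\alpha$.
\end{lem}

\begin{proof}
Each generator moves each point by at most one step, so $M^*(x)\le2|x|$.

If $e$ is a $\st$-edge, then its two sides are the preimages under $\pi$ of the two sides
of the edge $\pi e$. By \eqref{eq-section}, $e$ separates $i\zeta$ from $(i\zeta)x$
precisely when $\pi e$ separates $\zeta$ from $\zeta\,x|_i$. Replacing an $\sa$-edge by
an adjacent $\st$-edge moves one point to the other side, and so changes the count by at
most $2$. Hence
\begin{equation}\label{eq-M-rec}
   M^*(x)\le M^*(x|_0)+M^*(x|_1)+2.
\end{equation}

Assign the costs
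\[
   \nu(\sa)=1-\eta^3,\quad\nu(\sbb)=\eta^3,\quad\nu(\scc)=1-\eta^2,\quad
   \nu(\sd)=1-\eta\quad\text{and}\quad\nu(1)=0,
\]
and let $\|x\|$ be the least total cost of a word representing $x$. Then
$(1-\eta)|x|\le\|x\|\le|x|$. The equation for $\eta$ gives
$\nu(\sbb)=\nu(\scc)+\nu(\sd)$ and
\[
   \nu(s|_0)+\nu(s|_1)=\eta(\nu(s)+\nu(\sa))\quad\text{for }s\in\{\sbb,\scc,\sd\}.
\]
By the first identity, merging two adjacent letters from $\{\sbb,\scc,\sd\}$ does not
increase the cost. So $x$ has a cheapest word in which letters
$s_1,\dots,s_k\in\{\sbb,\scc,\sd\}$ alternate with at least $k-1$ letters $\sa$. Each
$s_j$ contributes one of its sections to $x|_0$ and the other one to $x|_1$, while the
sections of $\sa$ are trivial. The second identity thus yields
\begin{equation}\label{eq-contract}
   \bigl\|x|_0\bigr\|+\bigl\|x|_1\bigr\|\le\eta\sum_{j=1}^k(\nu(s_j)+\nu(\sa))
   \le\eta\|x\|+1.
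\end{equation}
By \eqref{eq-contract} and induction, the $2^n$ iterated sections of $x$ of order $n$
have total cost at most $\eta^n\|x\|+2^n$. Iterating \eqref{eq-M-rec} $n$ times, and
applying the trivial bound for $M^*$ to these sections, we get
\[
   M^*(x)\le C(\eta^n|x|+2^n).
\]
For $x\ne1$, take the least $n\ge0$ with $(2/\eta)^n\ge|x|$. Then
$\eta^n|x|\le2^n\le2|x|^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-Grig}]
Identify one orbit $\OO\subset\Xi$ with $\Z$, preserving adjacency. Then $M\le M^*$, so
Lemmas~\ref{lem-iso} and~\ref{lem-cross} show that
\begin{equation}\label{eq-I-Grig}
   I(r)\le Cr^\alpha,\quad r\ge1.
\end{equation}
Let $\Phi:\Z\to\R$ be increasing, with increments $1$ over the $\sa$-edges and
$2^{-1/(p-1)}$ over the $\st$-edges, and put $f(x)=\Phi(0\cdot x)$ for $x\in\Gr$. By
\eqref{eq-two-of-three}, each vertex of the Cayley graph has one edge carrying the flux
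$1$, two edges carrying the flux $\frac12$ in the opposite direction, and one edge on
which $f$ is constant. Hence $f$ is $p$-harmonic in $(X,ds)$, and $|\nabla f|\le1$.

If $f$ is constant on the edge $\{x,xs\}$, then $s=s's''$, where
$\{s,s',s''\}=\{\sbb,\scc,\sd\}$. Both edges of the path $x$, $xs'$, $xs$ have
$|\nabla f|=2^{-1/(p-1)}$. So $f$ is a height function, with $N=2$.

\ref{G-w}
The gauge $\om(r)=r^{-1/9}$ satisfies $I=O(\om^2L)$, by \eqref{eq-I-Grig} and since
$\alpha<\frac79$. Apply Proposition~\ref{prop-graph} with $w_0=1$ and $R$ large.

\ref{G-Q}
Use \ref{G-w} with $0<\eps<1$ such that $(1+\eps)/(1-\eps)\le Q$.

\ref{G-sub}
Use \ref{G-w} with $p=2$ and $\eps=\frac13$, and multiply the weight by $\frac34$.
Lemma~\ref{lem-two} then gives a weight with values in $\{\frac12,1\}$ which admits a
nonconstant bounded harmonic function. Insert a midpoint into each edge of weight
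$\frac12$, and extend the function by the average of its values at the endpoints. The
extension is harmonic for the simple random walk on the new graph.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-groups}]
The assumptions do not depend on the generating set. In both cases we choose $S$ so that
Theorem~\ref{thm-graph} applies.

\ref{c-ind}
Let $\chi:\Gamma\to\Z$ be the homomorphism, and fix $t$ with $\chi(t)=1$. Adding $t$ to
the generators and replacing each generator $s\in\ker\chi$ by $st$, and then
symmetrizing, we get $S$ with $S\cap\ker\chi=\varnothing$. The fluxes of $\chi$ through
$\{x,xs\}$ and $\{x,xs^{-1}\}$ cancel. Hence a multiple of $\chi$ is a height function
for $w_0=1$, with all edges steep.

Moreover, $\Fol(I(r))\le\#(\Gamma\cap B(1,r))\le e^{Cr}$ for $r\ge1$. For those $r$ with
$I(r)\ge\sqrt r$, the assumption therefore gives $I(r)\log\log I(r)=o(r)$, where
$\log\log I(r)\ge\frac12\log\log r$ if $r$ is large. Thus $I=o(L)$.

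\ref{c-line}
By assumption there is a finite symmetric generating set $S_0$ containing elements $s_k$
with $k\cdot s_k=k+1$, $k\in\Z$. Let $S=(S_0\cup S_0^2)\setminus\{1\}$.
Lemma~\ref{lem-iso} shows that $I=o(L)$. The displacements $|j\cdot s-j|$, $j\in\Z$,
$s\in S$, are bounded, and hence so are the numbers
\[
   T_k=\sum_{\substack{(j,s)\in\Z\times S\\ j\le k<j\cdot s}}(j\cdot s-j)^{p-1},
   \quad k\in\Z.
\]
Let $T=\sup_kT_k$ and $f(x)=0\cdot x$. Whenever $f(x)=k$, give the edge $\{x,xs_k\}$ the
weight $w_0=1+T-T_k$. All other edges get the weight $w_0=1$. As $S$ is symmetric,
\[
   \sum_{s\in S}|k\cdot s-k|^{p-2}(k\cdot s-k)=T_k-T_{k-1}.
\]
At a vertex $x$ with $f(x)=k$, the additional weights on $\{x,xs_k\}$ and
$\{xs_{k-1}^{-1},x\}$ contribute the flux $(T-T_k)-(T-T_{k-1})$. The total flux is zero,
so $f$ is $p$-harmonic in $(X,w_0\,ds)$.

Call an edge steep if $f$ is nonconstant on it. If $s\in S_0$ fixes $k=f(x)$, then
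$x$, $xss_k$, $xs$ is a path of two steep edges. It follows that the endpoints of every
edge are joined by at most four steep edges. Hence a multiple of $f$ is a height function.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-mfld}]
The fundamental group of a closed orientable surface $Y_0$ of genus $4$ maps onto the
free group of rank $4$, and thus onto $\Gr$. Fix a Riemannian metric on $Y_0$, let $Y$ be
the corresponding covering, and let $X=Y\times\R$. This is a normal covering of
$Y_0\times\mathbf{S}^1$ with deck group $\Gr\times\Z$, so it has subexponential growth.
The projection onto $\R$ is $p$-harmonic with gradient of length $1$.

To estimate $F_p$ we discretize as in Kanai~\cite{Kanai}. Let $B\subset Y$ be a ball
whose translates $xB$, $x\in\Gr$, cover $Y$. Let $\psi$ be a Lipschitz function on $Y$,
supported within distance $r\ge1$ of a fixed point, and let $\bar\psi(x)$ be its mean
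over $xB$. Choose a bounded smooth domain containing $B$ and all $sB$, $s\in S$. Its
translates have bounded overlap, and the $1$-Poincar\'e inequality on them gives
\[
   \|\psi\|_{L^1(Y)}\le C\sum_{\Gr}|\bar\psi|+C\|g_\psi\|_{L^1(Y)}
   \qquad\text{and}\qquad
   \sum_E|\nabla\bar\psi|\le C\|g_\psi\|_{L^1(Y)}.
\]
Since $Y$ is quasi-isometric to $\Gr$, the function $\bar\psi$ vanishes outside
$B(1,Cr)$. Hence, by \eqref{eq-coarea} and \eqref{eq-I-Grig},
$\|\psi\|_{L^1(Y)}\le Cr^\alpha\|g_\psi\|_{L^1(Y)}$. For $\phi\in\Lipc(B(x_0,r))$, we
apply this to $\psi=|\phi(\,\cdot\,,t)|^p$, integrate in $t$ and use H\"older's
inequality. This shows that $F_p(r)\le Cpr^\alpha$ in $X$, and
Theorem~\ref{thm-metric} applies.
\end{proof}

\section{Examples at the threshold and Theorem~\ref{thm-sharp}}\label{sect-ex}

We conclude with spaces whose Friedrichs constants are smaller than the Euclidean ones
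by a prescribed factor $K(r)$, while their ``spheres'' are covered by Harnack chains of
length $O(K(r))$.

\begin{example}\label{ex-sharp}
Let $K:[0,\infty)\to[1,\infty)$ be continuous and nondecreasing, and such that
$\ell(r)=(1+r)/K(r)$ is also nondecreasing. Put
\[
   v(r)=\exp\int_0^r\frac{dt}{\ell(t)}\qquad\text{and}\qquad
   P_r=[-v(r),v(r)]\times[-r,r].
\]
For $(s,z)\in\R^2$, let $\varrho(s,z)$ be the least $r\ge0$ with $(s,z)\in P_r$. Let $X$
be $\R^2$, with $x_0=(0,0)$, equipped with the Lebesgue measure and with the length
metric given by the continuous Riemannian metric
\[
   a^2\,ds^2+dz^2,\qquad\text{where }a=\frac{\ell(\varrho)}{v(\varrho)}.
\]
This metric is locally bi-Lipschitz equivalent to the Euclidean one, so the local
doubling property and Poincar\'e inequality hold. Moreover,
\[
   g_u=(a^{-2}u_s^2+u_z^2)^{1/2}.
\]
Wherever $\varrho>0$, it equals $|z|$ or $v^{-1}(|s|)$. As $v'=v/\ell$, we see that
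$g_\varrho\le1$ a.e. Hence $B(x_0,r)\subset P_r$ and $X$ is proper. We shall verify the
following properties:
\begin{enumerate}
\item\label{e-f} $f(s,z)=z$ is $p$-harmonic and $g_f=1$.
\item\label{e-F} $F_p(r)\le p(1+r)/K(r)$.
\item\label{e-L} There is $C_1>0$, depending only on $p$ and $Q$, such that all bounded
$Q$-quasiharmonic functions in $X$ are constant whenever
\begin{equation}\label{eq-series}
   \sum_{k=0}^\infty e^{-C_1K(2^k)}=\infty.
\end{equation}
\end{enumerate}

For \ref{e-f}, note that $g_{f+\phi}^p\ge|1+\phi_z|^p\ge1+p\phi_z$ and
$\int_{\phi\ne0}\phi_z\,d\mu=0$ when $\phi\in\Lipc(X)$.

For \ref{e-F}, let $\phi\in\Lipc(B(x_0,r))$. Since $|s|a\le\ell(\varrho)\le\ell(r)$ in
$P_r$,
\[
   \int_X|\phi|^p\,d\mu=-\int_Xs\,\partial_s|\phi|^p\,d\mu
   \le p\,\ell(r)\int_X|\phi|^{p-1}g_\phi\,d\mu,
\]
and H\"older's inequality gives the claim.

To prove \ref{e-L}, let $r\ge1$ and $r_\pm=r\pm\frac12\ell(r)$, so that
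$0\le r_-<r_+\le2r$. The monotonicity of $K$ and $\ell$ implies that
$\frac12\ell(r)\le\ell\le\frac32\ell(r)$ on $[r_-,r_+]$. Therefore
\begin{equation}\label{eq-v}
   e^{1/3}\le\frac{v(r_+)}{v(r)}\le e\qquad\text{and}\qquad
   e^{1/3}\le\frac{v(r)}{v(r_-)}\le e.
\end{equation}
For $(s_0,z_0)\in\partial P_r$, consider the rectangle
\[
   T=\bigl\{(s,z):|s-s_0|<\tfrac18v(r)\text{ and }|z-z_0|<\tfrac18\ell(r)\bigr\}.
\]
By \eqref{eq-v}, $T\subset P_{r_+}\setminus P_{r_-}$, and $a$ is comparable to
$\ell(r)/v(r)$ in $T$, with absolute constants. Rescaling the two coordinates so that $T$
becomes $(-1,1)^2$ thus turns a $Q$-quasiharmonic function $u$ into a quasiminimizer of
the Euclidean $p$-energy, with a constant depending only on $p$ and $Q$. If $u\ge0$ in
$P_{2r}$, then the Harnack inequality of DiBenedetto--Trudinger~\cite{DT} gives
$\sup u\le C(p,Q)\inf u$ on the concentric rectangle $\frac12T$.

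Any two points of $\partial P_r$ are connected by a chain of at most
$C(1+r/\ell(r))\le2CK(r)$ such smaller rectangles. Hence
\[
   \max_{\partial P_r}u\le e^{C_1K(r)}\min_{\partial P_r}u.
\]
By the maximum principle (see \cite[Theorem~3.2]{BBLiouville}), $\partial P_r$ can here
be replaced by $P_r$. For an arbitrary $Q$-quasiharmonic $u$, we apply this to
$u-\min_{P_{2r}}u$ and obtain
\[
   \osc_{P_r}u\le(1-e^{-C_1K(r)})\osc_{P_{2r}}u.
\]
If $u$ is bounded and \eqref{eq-series} holds, then iteration over $r=2^k$ shows that $u$
is constant in every $P_r$. This proves \ref{e-L}.
\end{example}

\begin{proof}[Proof of Theorem~\ref{thm-sharp}]
The constant $C_1$ in Example~\ref{ex-sharp} does not depend on $K$. We may therefore take
\[
   K(r)=\max\{1,\,C_1^{-1}\log\log(16+r)\}.
\]
Then $K'/K\le1/(1+r)$ a.e., so $\ell$ is nondecreasing, and $F_p(r)=O(r/{\log\log r})$.
For large $k$, the terms in \eqref{eq-series} equal $1/{\log(16+2^k)}$, and thus the
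series diverges.
\end{proof}

\begin{remark}
If $K(r)=o(\log\log r)$ in Example~\ref{ex-sharp}, then \eqref{eq-series} holds for every
$C_1$. For each $0<\theta<1$, the choice $K(r)=(\log\log(16+r))^\theta$ therefore gives
one space which satisfies Theorem~\ref{thm-metric}\,\ref{m-f}, has
$F_p(r)=O(r/(\log\log r)^\theta)$, and obeys the Liouville theorem for all $p$ and $Q$
simultaneously.
\end{remark}

\end{document}
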